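# The Bogomolny–Schmit lower bound for the variance of the number of nodal domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $N_n$ be the number of nodal lines of a Gaussian spherical harmonic of degree $n$. We prove that $cn^2\le \operatorname{Var}N_n\le C_\varepsilon n^{9/4+\varepsilon}$ for large $n$. The lower bound has the order predicted by Bogomolny and Schmit. The best previous bounds, due to Nazarov and Sodin, were $n^\sigma$, with a small unspecified $\sigma>0$, and $n^{4-2/15}$.

## 1. Introduction

Angst and Poly [AP] regard the nodal volume of a Gaussian field as a function on Gaussian space and ask how much randomness it carries. Their work, and its extension by Peccati and Stecconi [PS], uses the fact that the volume is an integral of a local quantity. The same fact underlies the variance asymptotics [W] and the central limit theorem [MRW] for the nodal length of random spherical harmonics. We study the corresponding question for the number of nodal components, which has no local formula.

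Let $f$ be the Gaussian spherical harmonic of degree $n$ on the two-dimensional sphere. Almost surely its zero set $Z(f)$ consists of $N_n$ disjoint smooth loops, which cut the sphere into $N_n+1$ nodal domains. The percolation model of Bogomolny and Schmit [BS] predicts that both the mean and the variance of $N_n$ have order $n^2$. To our knowledge, the best previous results are the following.

- Nazarov and Sodin [NS1] proved $\mathbb EN_n\sim cn^2$ and a concentration inequality which gives $\operatorname{Var}N_n\le Cn^{4-2/15}$.
- In [NS2] they stated the prediction as $n^{2-\varepsilon}<\operatorname{Var}N_n<n^{2+\varepsilon}$ and proved $\operatorname{Var}N_n\ge n^\sigma$ for some small $\sigma>0$.
- For the random plane wave in a box of side $R$, Beliaev, McAuley and Muirhead proved the upper bound $CR^{7/2}$ [BMM3]. Their lower bounds for this field [BMM1] exclude the nodal level.
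- Variance of volume order is known for classes of fields with integrable covariance [BMM1, BMM2, BMM3, M]. Here the covariance oscillates and decays only like $\mathrm{distance}^{-1/2}$.

**Theorem 1.** *There is $c>0$ such that, for every $\varepsilon>0$ and all large $n$,*
$$cn^2\le \operatorname{Var}N_n\le C_\varepsilon\, n^{9/4+\varepsilon}.$$

This proves the lower half of the prediction, with no loss of $n^\varepsilon$. The upper bound falls short of the prediction by a factor $n^{1/4}$.

Both bounds use an estimate on long nodal lines. From now on the sphere $S$ has radius $\rho=\sqrt{n(n+1)}$, so that $\Delta f+f=0$.

**Theorem 2.** *Let $Y(o,r)$ be the number of nodal loops of diameter at least $r/10$ that meet the ball $B(o,10r)$. For $r\ge1$, uniformly in large $n$,*
$$\mathbb E\,Y(o,r)^2\le C_\varepsilon\, r^{3/2+\varepsilon}.$$

The nodal length alone gives only $Cr^2$. Improving the exponent $3/2$ to $1$ would give the upper half of the prediction (Section 7).

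**Idea of the lower bound.** The field has only $2n+1$ degrees of freedom and cannot be modified locally. The difficulty is to exclude that fluctuations in the number of small loops are cancelled by long loops.

Write $f=f_0+\beta g$, with $f_0,g$ independent and $\beta$ small but *independent of $n$*. Given $f_0$, the topology is decided at nearly singular spots, which have density about $\beta$. We test $N_n$ against a sum $G$ of Hermite polynomials of the values of $g$ at certain saddles, where a small loop can detach. In a ball of radius $r$, these saddles contribute a covariance of order $\beta r^2$.

Each long loop can be explored by revealing $g$ only at the spots it visits. If there are $Y$ loops of size $r\ge1/\beta$, a revealment inequality bounds their covariance with $G$ by about $\beta r^2\sqrt{Y/r}$. By Theorem 2, the sum of the factors $\sqrt{Y/r}$ over these dyadic scales is small.

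**Credit.** The splitting $f_0+\beta g$ and the resulting loop model come from [NS2], where $\beta$ is roughly $n^{-2}$. The combination of unstable discs with Gaussian isoperimetry comes from [NS1]. Lemma 7 adapts an argument of Schramm and Steif [SS]. Exploring one component at a time is in the spirit of [AKN], the subdivision of arcs is in the spirit of [AB], and Proposition 5 uses an entropy argument as in [RV].

## 2. Preliminaries

Throughout, $n$ is large, and $A\lesssim B$ means $A\le CB$. Let $\mathcal H=\{u:\Delta u+u=0\}$, with $\|u\|^2=(2n+1)|S|^{-1}\int_Su^2$. Then $f$ is the standard Gaussian vector of $\mathcal H$. We have $u(x)=\langle u,K_x\rangle$, where $\|K_x\|=1$ and $K_{-x}=(-1)^nK_x$. In normal coordinates, $f$ converges locally in law, with all derivatives, to the random plane wave with covariance $J_0(|x-y|)$.

Let $e^x_m$, $|m|\le n$, be the orthonormal complex eigenbasis for rotations about $x$, with $e_0^x=K_x$. Let $P_{x,s}$ be the projection onto the modes $|m|\le s$. It is a real operator. Put
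$$D(x,y)=1+\min\{d(x,y),d(x,-y)\},\qquad \mu\varphi=|\varphi|+|\nabla\varphi|^2 .$$
Fix a maximal $1$-separated subset of $S$ and call its points *sites*. Write $\|u\|_z=\|u\|_{C^3(B(z,4))}$.

When a large parameter $\Lambda$ has been specified, $A\lessapprox B$ means $A\le\Lambda^CB$. An event is *overwhelming* if its complement has probability $\lesssim e^{-c\Lambda^2}$.

**Lemma 1.**

(a) *For $R\ge1$, $\sum_{\text{sites }z\in B(o,R)}\|u\|_z^2\lesssim R\|u\|^2$. Also $\mathbb P(\|f\|_z>t)\lesssim e^{-ct^2}$.*

(b) *If $r\ge1$ and $s\ge10r$, then $\mathbb E\|f-P_{o,s}f\|^2_{C^3(B(o,r))}\lesssim e^{-s}$.*

(c) *If $s\ge1$ and $|m|\le s$, then $\|P_{x,s}e^y_m\|^2\lesssim s/D(x,y)$. Hence $\|P_{x,s}P_{y,s}\|_{HS}^2\lesssim s^2/D(x,y)$.*

(d) *$\mathbb P(\operatorname{length}(Z(f)\cap B(z,4))>t)\lesssim e^{-ct}$.*

(e) *Every nodal loop has diameter $\gtrsim1$, and a ball of radius $r$ contains $\lesssim r^2$ loops.*

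*Proof.* (a) By [So], an $L^2$-normalized eigenfunction of frequency $\lambda$ on a compact manifold has mass $\lesssim t$ in each ball of radius $t\ge1/\lambda$. In our normalization, $\int_{B(o,R)}u^2\lesssim R\|u\|^2$. Elliptic estimates give $\|u\|_z\lesssim\|u\|_{L^2(B(z,5))}$. This proves the first claim and $\mathbb E\|f\|_z\lesssim1$. Gaussian concentration gives the second.

(b) The Legendre polynomial satisfies $|P_n^{(m)}|\le P_n^{(m)}(1)$ on $[-1,1]$. The formula for associated Legendre functions then gives $|e^o_{\pm m}(x)|\le(d(o,x)/2)^m/m!$. Sum the squares over $m>s$ on $B(o,r+1)$ and use elliptic estimates.

(c) We may assume $D(x,y)\ge100s$. We have $|\langle e_{m'}^x,e_m^y\rangle|=|d^n_{m'm}(\theta)|$, where $\theta=d(x,y)/\rho$ and $d^n_{m'm}$ is the Wigner function. The function $v=\sqrt{\sin\theta}\,d^n_{m'm}$ satisfies $\int_0^\pi v^2=2/(2n+1)$ and
$$v''+Qv=0,\qquad Q=(n+\tfrac12)^2-\frac{m^2+m'^2-2mm'\cos\theta-1/4}{\sin^2\theta}.$$
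On the interval $\{\rho\sin\theta\ge10s\}$ we have $Q\asymp n^2$, and $Q$ has a bounded number of monotonicity intervals. The energy $\mathcal E=v^2+v'^2/Q$ satisfies $|(\log\mathcal E)'|\le|(\log Q)'|$, so it is constant there up to a bounded factor. This interval contains $[\pi/4,3\pi/4]$, where $v$ oscillates, so $\mathcal E\lesssim\int v^2\lesssim1/n$. Thus $|\langle e_{m'}^x,e_m^y\rangle|^2\lesssim1/D(x,y)$. Sum over $m'$.

(d) On a great circle, $f$ is stationary with frequencies in $[-1,1]$. Hence $\mathbb E\sup_I|f^{(k)}|\lesssim1$ on any segment $I$ of length $8$, uniformly in $k$. If $f$ has $k$ zeros in $I$, then $|f|\le8^k\sup_I|f^{(k)}|/k!$ on $I$. This has probability $\lesssim(8^k/k!)^{1/2}$. Crofton's formula and Jensen's inequality now give an exponential moment for the length.

(e) By the Faber–Krahn inequality, every nodal domain has area $\gtrsim1$. ∎

**Lemma 2.** *Let $0<\delta\le1\le\Lambda$.*

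(a) *If $\varphi$ is a random function whose $1$-jet has density $\lesssim1$ at each point of $B(z,2)$, then*
$$\mathbb P\Big(\min_{B(z,1)}\mu\varphi\le\delta,\ \|\varphi\|_z\le\Lambda\Big)\lesssim\delta\Lambda^2.$$

(b) *Fix $b>0$ and let $d(z,z')\le\rho$. Consider the event that $\|f\|_z,\|f\|_{z'}\le\Lambda$ and $\mu f\le\delta$ at two points $x\in B(z,1)$, $y\in B(z',1)$ with $d(x,y)\ge b$. Its probability is $\lesssim_b\delta^2\Lambda^4$.*

*Proof.* On the event in (a), $\mu\varphi\le7\delta$ on a disc of radius $\sqrt\delta/\Lambda$. The expected area of $\{\mu\varphi\le7\delta\}\cap B(z,2)$ is $\lesssim\delta^2$. Apply Markov's inequality.

The same argument on pairs of points proves (b), provided the two $1$-jets have bounded joint density when $d(x,y)\ge b/2$. At large distances this follows from Lemma 1(c). At bounded distances it follows by compactness from the linear independence of the plane wave's $1$-jets at distinct points.

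To check this independence, suppose $\sum_k(a_k+i\,b_k\cdot\omega)e^{i\omega\cdot x_k}=0$ for all $\omega=(\cos t,\sin t)$. Continue analytically and let $\operatorname{Im}t\to\infty$ with $\operatorname{Re}t$ generic. The exponentials have distinct growth rates, so all coefficients vanish. ∎

**Lemma 3 (moving zeros).** *Let $\varphi_t=\varphi_0+tu$, $0\le t\le1$, be smooth on an open set $O$. Suppose that at each point of $O$ there are a comparison function $\varphi_*$ and a number $\alpha$ such that, at that point, $\mu\varphi_*>0$ and*
$$|\varphi_i-\varphi_*|+|\nabla(\varphi_i-\varphi_*)|\le\alpha\le\tfrac1{10}\min(1,\mu\varphi_*),\qquad i=0,1 .$$
*Then every zero of $\varphi_t$ in $O$ is regular. As long as it stays in $O$, the flow of $-u\nabla\varphi_t/|\nabla\varphi_t|^2$ carries $Z(\varphi_0)$ homeomorphically to $Z(\varphi_t)$. It fixes common zeros of $\varphi_0$ and $\varphi_1$. Its speed is at most $3\alpha/\sqrt{\mu\varphi_*}<1/2$.*

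*Proof.* At a zero of $\varphi_t$ we have $|\varphi_*|\le\alpha$. So $|\nabla\varphi_*|^2\ge0.9\,\mu\varphi_*$ and $|\nabla\varphi_t|\ge0.8\sqrt{\mu\varphi_*}$, while $|u|\le2\alpha$. The value of $\varphi_t$ is constant along the flow. ∎

### Decomposition by scale

Fix $r_0\ge2$. Let $r_j=2^jr_0$ and $\zeta(t)=\min\{1,(2-t)_+\}$. Put $\zeta_0(t)=\zeta(t/r_0)$ and $\zeta_j(t)=\zeta(t/r_j)-\zeta(t/r_{j-1})$ for $j\ge1$. For a nonempty compact set $\Gamma$ and a function $\varphi$, define
$$w_{j,o}(\Gamma)=\zeta_j(\operatorname{diam}\Gamma)\,\frac{r_j^2\,(1-d(o,\Gamma)/r_j)_+}{\int_S(1-d(y,\Gamma)/r_j)_+\,dy},\qquad F_{j,o}(\varphi)=\sum_\Gamma w_{j,o}(\Gamma),$$
where the sum is over the components of $Z(\varphi)$. Then
$$N_n=\sum_jN^{(j)},\qquad N^{(j)}=r_j^{-2}\int_SF_{j,o}(f)\,do. \tag{1}$$
Only scales $r_j\le2\pi\rho$ occur. We drop the indices $j,o$ when they are fixed.

The weight $w$ is bounded, is $(C/r)$-Lipschitz for the Hausdorff distance, and vanishes unless $\Gamma\subset B(o,3r)$. Thus $F(f)\lesssim r^2$. For $j\ge1$ we also have $F(f)\lesssim Y(o,r)$.

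**Lemma 4.** *If $s\ge50r$, then $\big\|F(f)-\mathbb E[F(f)\mid P_{o,s}f]\big\|_2\lesssim e^{-cs}$.*

*Proof.* By Lemmas 1 and 2, outside an event of probability $\lesssim e^{-cs}$ we have $\mu f\ge e^{-s/10}$ and $\|f-P_{o,s}f\|_{C^1}\le e^{-s/4}$ on $B(o,5r)$. Lemma 3 then gives $|F(f)-F(P_{o,s}f)|\lesssim re^{-s/5}$. So $\min\{F(P_{o,s}f),Cr^2\}$ approximates $F(f)$ with the required accuracy. The conditional expectation is at least as good. ∎

## 3. Waves cannot concentrate on the nearly singular set

**Proposition 5.** *Let $R\le\rho/2$ be large, $\Lambda=\log R$ and $R^{-2}\le\delta\le1$. Let $U_\delta$ be the set of sites $z\in B(o,R)$ with $\min_{B(z,1)}\mu f\le\delta$. With overwhelming probability,*
$$|U_\delta\cap B(y,t)|\lessapprox1+\delta t^2\quad\text{for all }y,t, \tag{2}$$
$$\sum_{z\in U_\delta}\|u\|_z^2\lessapprox(1+\delta R)\|u\|^2\quad\text{for all }u\in\mathcal H. \tag{3}$$

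*Proof.* Let $J=\Lambda^2$ and $Q_z=P_{z,J}$. Let $U$ be the set of sites in $B(o,R)$ with $\min_{B(z,1)}\mu(Q_zf)\le5\delta$ and $\|Q_zf\|_z\le2\Lambda$. By Lemma 1(a,b), $U_\delta\subset U$ with overwhelming probability. We prove (2) and (3) for $U$.

*Free sequences.* Call $z$ *free* for a projection $P$ if $\|PQ_z\|\le1/2$. In that case the conditional covariance of $Q_zf$ given $Pf$ is at least $\frac34Q_z$. So Lemma 2(a) gives
$$\mathbb P(z\in U\mid Pf)\le p:=C\delta\Lambda^2 .$$
Call a sequence $z_1,\dots,z_k$ free if each $z_i$ is free for the projection onto the span of the ranges of $Q_{z_1},\dots,Q_{z_{i-1}}$. The event $z\in U$ depends only on $Q_zf$. Hence a free sequence lies in $U$ with probability at most $p^k$.

For a set $W$ of sites, let $\kappa(W)=\max_{z\in W}\sum_{z'\in W}D(z,z')^{-1}$. Suppose that $\operatorname{rank}P\le3kJ$ and no site of $W$ is free for $P$. By Lemma 1(c),
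$$\frac{|W|}4\le\operatorname{tr}\Big(P\sum_{z\in W}Q_z\Big)\le\|P\|_{HS}\Big\|\sum_{z\in W}Q_z\Big\|_{HS}\lesssim\big(kJ\cdot|W|J^2\kappa(W)\big)^{1/2}.$$
Thus $|W|\lesssim kJ^3\kappa(W)$. Since $\kappa(W)\lesssim|W|^{1/2}$ for every set of sites, we also have $|W|\lesssim k^2J^6$.

Let $E$ be a deterministic set of sites, and let $M\ge2ep|E|$. Suppose that $|E\cap U|\ge M$, and that for each $P$ of rank at most $3kJ$, at most $M/2$ sites of $U$ fail to be free. Then $E\cap U$ contains at least $(M/2)^k$ free sequences of length $k$. Their expected number is at most $(p|E|)^k$, so this has probability at most $e^{-k}$. Consequently, for every $k\ge1$ and every number $\kappa$,
$$\mathbb P\big(|E\cap U|\ge C(k^2J^6+p|E|)\big)\le e^{-k}, \tag{4}$$
$$\mathbb P\big(\kappa(U)\le\kappa,\ |E\cap U|\ge C(kJ^3\kappa+p|E|)\big)\le e^{-k}. \tag{5}$$

Apply (4), with $k=\lceil\Lambda^2\rceil$, to balls of dyadic radius centred at sites. This proves (2). It follows that $\kappa(U)\lessapprox1+\delta R$ with overwhelming probability.

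*Uniformity in $u$.* Put $\|u\|_*=\max_z\|u\|_z$, over sites in $B(o,R)$. Then $\mathbb E\|f\|_*\lesssim\sqrt\Lambda$. The dual Sudakov inequality [LT, §3.3] states that the unit ball of $\mathcal H$ has an $\eta$-net for $\|\cdot\|_*$ of cardinality at most $\exp(C\eta^{-2}(\mathbb E\|f\|_*)^2)$. Here this is at most $\exp(C\Lambda\eta^{-2})$.

For $v$ in the net, the set $E_v=\{z:\|v\|_z\ge\eta\}$ has size $\lesssim R\eta^{-2}$ by Lemma 1(a). Apply (5) to all these sets with $k=\lceil\Lambda^2\eta^{-2}\rceil$. With overwhelming probability, for all unit vectors $u$ and all dyadic $\eta\in[1/R,1]$,
$$\#\{z\in U:\|u\|_z\ge2\eta\}\lessapprox\eta^{-2}(1+\delta R).$$
Since $\|u\|_z\lesssim1$ and there are $\lesssim R^2$ sites, summing over $\eta$ proves (3). ∎

## 4. Long nodal lines

Choose $c_0>0$ so small that normal coordinates on balls of radius $100c_0\rho$ distort distances by a factor within $1\pm10^{-6}$. A *$t$-rectangle* is the set $[-t,t]\times[-0.99t,0.99t]$ in some normal coordinates. A *crossing* is an arc in the rectangle joining its left and right sides.

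**Lemma 6.** *Let $t\le c_0\rho$ be large and $\Lambda=\log t$. With overwhelming probability, a given $t$-rectangle has $\lessapprox t^{3/4}$ disjoint nodal crossings.*

*Proof.* Let $o$ be the centre. Let $A\subset\mathcal H$ be the set of $f$ which have $k$ disjoint nodal crossings and satisfy the following overwhelming conditions:

- zero is a regular value of $f$;
- (2) and (3) hold in $B(o,3t)$ for all dyadic $\delta\in[t^{-1/2},1]$;
- the nodal length in $B(z,4)$ is at most $\Lambda^2$ for each site $z\in B(o,3t)$.

It suffices to show that $\mathbb P(A)\ge e^{-\Lambda^2}$ implies $k\lessapprox t^{3/4}$.

Let $A'$ be the image of $A$ under a quarter turn about $o$. It has the same probability. By Gaussian concentration there are $f\in A$ and $f'\in A'$ such that $u=f'-f$ has norm $\lesssim\Lambda$.

Call a site $z\in B(o,3t)$ *bad* if $10\|u\|_z\ge\min\{1,\min_{B(z,1)}\mu f\}$. There are $\lessapprox t^{3/2}$ bad sites. Indeed, (2) gives this bound for those with $\|u\|_z\le t^{-1/2}$. For dyadic $\delta\in[t^{-1/2},1/2]$, those with $\delta/2<10\|u\|_z\le\delta$ lie in $U_\delta$, so by (3) their number is $\lessapprox\delta^{-2}(1+\delta t)\lesssim t^{3/2}$. Those with $10\|u\|_z>1/2$ number $\lessapprox t$ by Lemma 1(a).

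By the length bound, a ball of radius $4$ meets $\lessapprox1$ of the $k$ crossings of either function. So one horizontal crossing $\gamma$ of $f$ passes within distance $2$ of only $\lessapprox t^{3/2}/k$ bad sites. Call this set of sites $V$.

We claim that each vertical crossing $\gamma'$ of $f'$ passes within distance $3$ of $V$. The arcs $\gamma$ and $\gamma'$ meet at some point $y$. If $d(y,V)\le2$ we are done. Otherwise follow $\gamma$ from $y$ until it comes within distance $2$ of $V$ or reaches the left side. Lemma 3, with $\varphi_*=f$, moves this subarc by less than $1/2$ into $Z(f')$ and fixes $y$. The image avoids the endpoints of $\gamma'$, which have height $\pm t$, so it is contained in $\gamma'$. Since $\gamma'\subset\{|x_1|\le0.99t\}$, the subarc cannot have reached the left side. This proves the claim.

Therefore $k\lessapprox|V|\lessapprox t^{3/2}/k$. ∎

**Proof of Theorem 2.** By covering the sphere with boundedly many balls, we may assume $r\le c_0\rho$. Each loop counted by $Y$ contains an arc of diameter $r/20$ in $B(o,11r)$. If $\mathcal L$ is the nodal length in this ball, then $Y\lesssim\mathcal L/r$, and $\|\mathcal L\|_4\lesssim r^2$ by Lemma 1(d). So we may assume $r$ large. We subdivide the arcs as follows.

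Given an arc of diameter $t$, trim it so that its endpoints realize the diameter. Use normal coordinates centred at the midpoint of the endpoints, with both endpoints on the horizontal axis. Let $y_+\ge0$ and $-y_-\le0$ be the extreme heights of the arc. Call the arc *flat* if $y_++y_-\le0.9t$.

If it is not flat, cut it at a highest and a lowest point. The three pieces have diameters $t_i$ at least $0.99y_+$, $0.99y_-$ and $0.99(y_++y_-)$. By convexity,
$$\sum_it_i^{5/4}\ge(0.89t)^{5/4}(1+2^{-1/4})\ge t^{5/4}.$$
Repeat until every piece is flat or has diameter at most $r^\varepsilon$. The process terminates, because each piece is shorter than its parent by at least $0.4r^\varepsilon$. We obtain
$$Yr^{5/4}\lesssim r^{\varepsilon/4}\mathcal L+\sum_{\text{flat pieces, }t_i>r^\varepsilon}t_i^{5/4}. \tag{6}$$

A flat arc of diameter $t$ lies in a horizontal strip of height $0.9t$. It therefore crosses every $t'$-rectangle with $t'\in[0.47t,0.48t]$ whose centre is within $t/1000$ of the middle of the strip and whose tilt is at most $1/1000$. So for each dyadic $t$ there is a deterministic family of $O(r^2/t^2)$ rectangles of size $\asymp t$, one of which is crossed by each flat arc in $B(o,11r)$ with diameter in $[t,2t]$.

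By Lemma 6, outside an event of probability $O_\varepsilon(r^{-100})$, the sum in (6) is at most
$$\sum_t t^{5/4}\,(r/t)^2\,t^{3/4}\log^Cr\le r^2\log^{C'}r .$$
On the exceptional event use $Y\lesssim\mathcal L/r$ and the Cauchy–Schwarz inequality. ∎

## 5. A revealment inequality

Let $g$ be standard Gaussian in $\mathcal H$, and let $(P_i)$ be a finite family of orthogonal projections. An *exploration* reveals vectors $P_ig$ one at a time. It chooses the next index, or stops, according to what it has seen. Let $\mathcal G$ be the final $\sigma$-field, and let $P$ be the projection onto the span of the revealed ranges. By induction on the steps, given $\mathcal G$, the vector $(I-P)g$ is standard Gaussian in $\ker P$.

Let $H_q$ be the monic Hermite polynomial of degree $q$.

**Lemma 7.** *Let $v_x$ be finitely many unit vectors with $\sup_x\sum_y|\langle v_x,v_y\rangle|^{q-1}\le2$, and let $G=\sum_xH_q(\langle g,v_x\rangle)$. For every exploration,*
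$$\mathbb E\big[\mathbb E[G\mid\mathcal G]^2\big]\le2q\cdot q!\ \mathbb E\sum_x\|Pv_x\|^2 .$$

*Proof.* Let $T=\sum_xv_x^{\otimes q}$, so that $\mathbb EG^2=q!\|T\|^2$. Given $\mathcal G$, the variable $G$ is a polynomial in $(I-P)g$. Its component in the $q$th chaos has kernel $(I-P)^{\otimes q}T$. Hence $\operatorname{Var}(G\mid\mathcal G)\ge q!\|(I-P)^{\otimes q}T\|^2$, and
$$\mathbb E\big[\mathbb E[G\mid\mathcal G]^2\big]\le q!\,\mathbb E\big\langle T,(I-(I-P)^{\otimes q})T\big\rangle .$$
The operator $I-(I-P)^{\otimes q}$ is at most the sum of the $q$ operators that apply $P$ to a single factor. So the right side is at most
$$q\cdot q!\ \mathbb E\sum_{x,y}\langle Pv_x,Pv_y\rangle\langle v_x,v_y\rangle^{q-1}.$$
Finally use $2|\langle Pv_x,Pv_y\rangle|\le\|Pv_x\|^2+\|Pv_y\|^2$. ∎

## 6. The lower bound

Let $q=40001$. Since $4$ divides $q-1$, we can fix $a>0$ such that $H_{q-1}\ge1/2$ on $[-a,a]$. Let $\beta$ be small and $n\ge n_0(\beta)$. Implied constants depend on neither $\beta$ nor $n$, and $o(\cdot)$ refers to $\beta\to0$. Put
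$$\Lambda=\log(1/\beta),\qquad\delta=\beta\Lambda^2,\qquad\ell=\beta^{-1/10},\qquad r_0=\beta^{-9/10}.$$
Let $f=f_0+\beta g$, with $f_0,g$ independent standard Gaussians in $\mathcal H$. The omitted normalization $(1+\beta^2)^{-1/2}$ does not affect $Z(f)$ or the estimates above.

### 6.1. Marked saddles and the test variable

The function $\cos x_1-\cos x_2$ is positive inside the square with vertices $0$, $(\pm\pi,\pi)$, $(0,2\pi)$. It has a saddle at level zero at each vertex. By the independence of $1$-jets in the proof of Lemma 2, some solution of $\Delta v+v=0$ has vanishing $1$-jet at $0$ and is negative at the other three vertices.

Let $\psi$ be $\cos x_1-\cos x_2$ plus a small positive multiple of $v$. Then $\psi$ has a nondegenerate saddle at $0$, at level zero. Two of its four nodal branches close up around a bounded positive lobe, close to the square.

By the Morse lemma and the implicit function theorem, there are $b,\eta>0$ with the following property. Suppose $\|\varphi-\psi\|_{C^3(B(0,10))}\le2\eta$ in normal coordinates at $x$.

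**(L)** The function $\varphi$ has a unique critical point $x'$ in $B(x,3b)$, and $|\nabla\varphi(y)|\gtrsim d(y,x')$ there. Its zero set meets $\partial B(x,3b)$ in four points. Two of them, bounding a positive arc of this circle, are joined by a nodal arc in $B(x,10)\setminus B(x,3b)$. If $\varphi(x')<0$, this nodal arc closes up to a loop, and the other two points are joined to each other inside $B(x,3b)$. If $\varphi(x')>0$, the ends of the arc are instead joined to the other two points.

Thus making the critical value negative detaches one small loop.

Let $X$ be the set of critical points $x$ of $f_0$ such that:

1. $|f_0(x)|\le a\beta$;
2. $\|\sigma_xf_0-\psi\|_{C^3(B(0,10))}<\eta$ for some sign $\sigma_x$ and some normal coordinates at $x$, of either orientation;
3. $\mu f_0>\delta$ on $B(x,\ell)\setminus B(x,b)$.

By (L), the sign $\sigma_x$ is unique. The set $X$ is $\ell$-separated, satisfies $X=-X$, and is defined equivariantly under rotations.

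Its expected number of points per unit area, $\lambda$, satisfies
$$\lambda\asymp\beta. \tag{7}$$
Indeed, by the Kac–Rice formula with weights [AW, Ch. 6], the points satisfying 1 and 2 have intensity
$$C\int_{-a\beta}^{a\beta}e^{-t^2/2}\,\mathbb E\big[|\det\nabla^2f_0(x)|\,\mathbf 1_{\text{condition 2}}\ \big|\ f_0(x)=t,\ \nabla f_0(x)=0\big]\,dt .$$
The conditional expectation is bounded above. It is also bounded below, because $\psi$ lies in the support of the plane wave conditioned to have vanishing $1$-jet at $0$, as its Fourier–Bessel expansion shows. These points are $b$-separated. By Lemmas 1(a) and 2(b), those violating condition 3 have intensity $\lessapprox\ell^2\beta^2=o(\beta)$. This proves (7).

Put $v_x=\sigma_xK_x$ and $\xi_x=\langle g,v_x\rangle$. Then $v_{-x}=v_x$. Define
$$G=\frac12\sum_{x\in X}H_q(\xi_x).$$
By Lemma 1(c), $\sum_{y\in X,\,y\ne\pm x}|\langle v_x,v_y\rangle|^{q-1}=o(1)$. Therefore $\mathbb E[G\mid f_0]=0$ and $\mathbb EG^2\lesssim\beta|S|$. We shall prove that, for a fixed point $o$,
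$$\sum_jr_j^{-2}\,\mathbb E[F_{j,o}(f)\,G]\le-c\beta. \tag{8}$$
By (1) and rotation invariance, this gives $\mathbb E[N_nG]\le-c\beta|S|$. Hence
$$\operatorname{Var}N_n\ge\frac{\mathbb E[N_nG]^2}{\mathbb EG^2}\gtrsim\beta|S|\asymp\beta n^2 .$$
Fixing one sufficiently small $\beta$ proves the lower bound. It remains to prove (8).

### 6.2. Localization and the largest scales

Fix $j$, and write $r=r_j$ and $R=r^{1.001}$. Let $G_R$ be the part of $G$ coming from $B(o,R)\cup B(-o,R)$. Then $\|G_R\|_2\lesssim\sqrt\beta R$. We claim that
$$|\mathbb E[F(f)(G-G_R)]|\lesssim r^{-10}. \tag{9}$$

Divide the rest of the sphere into the Voronoi cells of the sites. Each cell contains at most one point $x\in X$. For the cell of $z$, let $D=D(o,z)$ and $s=50r+\sqrt D$. By Mehler's formula and Lemma 1(c), given $f_0$, the conditional expectation of $H_q(\xi_x)$ with respect to $P_{o,s}g$ has $L^2$ norm
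$$\sqrt{q!}\,\|P_{o,s}K_x\|^q\lesssim(s/D)^{q/2}.$$
By Lemma 4, the cell contributes $\lesssim r^2(s/D)^{q/2}+e^{-cs}$. The sum over cells is $\lesssim r^2R^2(r/R)^{q/2}\lesssim r^{-10}$. This proves (9), and these errors contribute $o(\beta)$ to (8).

If $r>\beta^{-3}$, Theorem 2 and the Cauchy–Schwarz inequality give
$$r^{-2}|\mathbb E[F(f)G_R]|\lesssim r^{-2}\cdot r^{0.751}\cdot\sqrt\beta R=\sqrt\beta\,r^{-0.248}.$$
The sum over these scales is $\lesssim\beta^{1.24}$.

There remain $O(\Lambda)$ scales with $r_0\le r\le\beta^{-3}$. For these, $\log R\asymp\Lambda$ and $G_R=\sum_{x\in X\cap B(o,R)}H_q(\xi_x)$. Call a quantity *negligible* if it is $O(\beta^{1+c}r^2)$ for some fixed $c>0$. It suffices to show that $\mathbb E[F(f)G_R]$ is negligible for $j\ge1$ and is at most $-c\beta r^2$ for $j=0$.

### 6.3. Reduction to a loop model

In the rest of Section 6, the sets $U_\delta$ refer to $f_0$. Let $\Omega_0$ be the overwhelming event that, in $B(o,2R)$, the function $f_0$ satisfies (2) and (3) at the thresholds $\delta$ and $\sqrt\beta$, and has nodal length at most $\Lambda^2$ in each $B(z,4)$. The background and the discs below are defined on $\Omega_0$ and depend only on $f_0$.

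*The background.* For $j\ge1$ let $h=f_0$. For $j=0$ let
$$h=f_0-\delta\sum_{x\in X}\sigma_x\chi_x,$$
where $\chi_x$ is a fixed smooth bump, equal to $1$ on $B(x,2b)$ and supported in $B(x,3b)$. In this case $\mu h\gtrsim\delta$ on each $B(x,3b)$, because there $|f_0(y)|\le a\beta+Cd(x,y)^2$ and $|\nabla f_0(y)|\gtrsim d(x,y)$.

Let $W=\{y\in B(o,5r):\mu f_0(y)\le\delta\}$, with the balls $B(x,b)$, $x\in X$, removed when $j=0$. In both cases $\mu h\gtrsim\delta$ on $B(o,5r)\setminus W$.

*The discs.* Start with the discs $B(z,4)$ for which $B(z,1)$ meets $W$. Whenever two discs intersect, replace them by a disc containing both, whose radius is the sum of their radii. A disc of radius $t$ produced in this way contains at least $t/4$ sites of $U_\delta$.

All radii stay $\lessapprox1$. Otherwise the first radius exceeding a large power $\Lambda^C$ would be at most $2\Lambda^C$, contradicting (2).

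Now shrink each final radius by at most $1$, using the coarea inequality and the length bound to find a circle with few zeros. We obtain $M\lessapprox\beta r^2$ disjoint closed discs $B_i$, with centres $z_i$, such that:

- each $B_i$ has radius $\lessapprox1$ and contains a point of $W$;
- each point of $W$ lies in some $B_i$, at distance at least $2$ from its boundary;
- $h$ has $\lessapprox1$ zeros on each $\partial B_i$.

When $j=0$, condition 3 keeps these discs at distance at least $\ell/2$ from $X$, so $h=f_0$ on them.

Let $P_i=P_{z_i,s}$, where $s$ is a sufficiently large power of $\Lambda$. Let $\chi_i$ be a smooth cutoff with bounded gradient, supported in the interior of $B_i$ and equal to $1$ at distance at least $1$ from $\partial B_i$. Define
$$f^\flat=h+\beta g,\qquad\tilde f=h+\beta\sum_i\chi_iP_ig .$$
Given $f_0$, the function $\tilde f$ is known outside the discs. On $B_i$ it is determined by $P_ig$, a vector of dimension $\lessapprox1$.

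*Comparison.* Let $\Omega_1\subset\Omega_0$ be the event that, in addition:

- in $B(o,R)$, we have $\|g\|_z\le\Lambda$ and $\mu f\ge e^{-\Lambda^2/10}$, and $f$ has nodal length at most $\Lambda^2$ in each $B(z,4)$;
- $\|g-P_ig\|_{C^1(B_i)}\le e^{-\Lambda^2/4}$ for all $i$.

It is overwhelming by Lemmas 1 and 2. Work on $\Omega_1$.

If $j\ge1$, then $f^\flat=f$. If $j=0$, the two functions agree outside the balls $B(x,3b)$, $x\in X$. For $x\in X\cap B(o,5r)$, property (L) applies to both $\sigma_xf$ and $\sigma_xf^\flat$. They have the same critical point $x'$, and
$$\sigma_xf(x')=\sigma_xf_0(x)+\beta\xi_x+O(\beta^2\Lambda^2),\qquad\sigma_xf^\flat(x')=\sigma_xf(x')-\delta<0. \tag{10}$$
Make the modifications one at a time. Each detaches a loop inside $B(x,10)$ exactly when $\sigma_xf(x')>0$. Apart from this, it changes at most two loops, each by $O(1)$ in Hausdorff distance. Therefore
$$|F(f)-F(f^\flat)+\Sigma|\lessapprox\beta r,\qquad\text{where }\ \Sigma=\sum_{x\in X}w(\{x\})\,\mathbf 1\{\sigma_xf(x')>0\}.$$
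For $j\ge1$ put $\Sigma=0$. In both cases, by Lemma 1(e) and the length bound, each unit ball in $B(o,4r)$ meets $\lessapprox1$ loops of $f^\flat$.

Next apply Lemma 3 to $f^\flat$ and $\tilde f$ on $B(o,5r)$.

- At points of $B_i$ at distance more than $1$ from $\partial B_i$, compare with $f$. The speed is $\lesssim e^{-c\Lambda^2}$.
- Elsewhere, compare with $h$. The speed is $\lesssim\beta\Lambda/\sqrt\delta=\sqrt\beta$.
- Where $\mu f_0\ge\sqrt\beta$, comparison with $f_0$ gives the better bound $\lessapprox\beta^{3/4}$.

Of the $\lesssim r^2$ loops in $B(o,4r)$, only $\lessapprox\sqrt\beta r^2$ come within distance $2$ of $U_{\sqrt\beta}$. These move by $\lesssim\sqrt\beta$, and the others move by $\lessapprox\beta^{3/4}$. Since $w$ is $(C/r)$-Lipschitz, we conclude that on $\Omega_1$,
$$|F(f)-F(\tilde f)+\Sigma|\lessapprox\beta^{3/4}r. \tag{11}$$
This error contributes $\lessapprox\beta^{3/4}r\cdot\sqrt\beta R$ to $\mathbb E[F(f)G_R]$, which is negligible.

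Below, every variable paired with $G_R$ is bounded by a power of $1/\beta$. So inserting or removing the indicators of $\Omega_0$ and $\Omega_1$ has a negligible effect.

### 6.4. Exploring the loops

We show that $\mathbb E[\mathbf 1_{\Omega_1}F(\tilde f)G_R]$ is negligible.

For a component $\Gamma$ of $Z(\tilde f)$, let $m(\Gamma)$ be the number of discs it meets. The components with $m(\Gamma)=0$ depend only on $f_0$. Their total weight, truncated at $Cr^2$, is uncorrelated with $G_R$.

Let $\mathcal C$ be a class of components with $m(\Gamma)\ge1$, with membership determined by $\Gamma$ and $f_0$. For each $i$ and each dyadic $m\le M$, put
$$\Phi_{i,m}=\min\Bigg\{\frac{\Lambda^C}m,\ \sum_{\substack{\Gamma\in\mathcal C,\ \Gamma\cap B_i\ne\emptyset\\ m\le m(\Gamma)<2m}}\frac{w(\Gamma)}{m(\Gamma)}\Bigg\},$$
and set $\Phi_{i,m}=0$ off $\Omega_0$. On $\Omega_1$, each disc meets $\lessapprox1$ loops of nonzero weight. So for large $C$ the truncation is inactive there, and $\sum_{i,m}\Phi_{i,m}=\sum_{\Gamma\in\mathcal C}w(\Gamma)$.

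Given $f_0$, the following exploration determines $\Phi_{i,m}$. Reveal $P_ig$. From each of the $\lessapprox1$ zeros on $\partial B_i$, follow its component of $Z(\tilde f)$, revealing $P_{i'}g$ on reaching a new disc $B_{i'}$. Stop following the component when it is complete or has met $2m$ discs. This reveals $\lessapprox m$ discs, so $\operatorname{rank}P\lessapprox m$.

Suppose that for some number $\tau$ the explorations always satisfy
$$\sum_{x\in X\cap B(o,R)}\|PK_x\|^2\lessapprox m\tau. \tag{12}$$
Lemma 7 and the bound $\Phi_{i,m}^2\lessapprox\Phi_{i,m}/m$ give
$$|\mathbb E[\Phi_{i,m}G_R\mid f_0]|\lessapprox\big(\tau\,\mathbb E[\Phi_{i,m}\mid f_0]\big)^{1/2}.$$
Sum over the $\lessapprox\beta r^2$ pairs $(i,m)$, take expectations, and apply the Cauchy–Schwarz inequality. We obtain
$$\Big|\mathbb E\sum_{i,m}\Phi_{i,m}G_R\Big|\lessapprox(\beta r^2\,\tau\,\nu)^{1/2},\qquad\nu=1+\mathbb E\big[\mathbf 1_{\Omega_1}\#\{\Gamma\in\mathcal C:w(\Gamma)\ne0\}\big]. \tag{13}$$

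Condition (12) always holds with $\tau=1+\beta R$. Indeed, its left side equals $\sum_u\sum_xu(x)^2$, where $u$ runs over an orthonormal basis of the range of $P$. The points of $X$ lie within distance $1$ of distinct sites of $U_\delta$, so (3) applies to each $u$.

**The case $j\ge1$.** Let $\mathcal C$ consist of all components with $m(\Gamma)\ge1$. On $\Omega_1$, those of nonzero weight correspond to distinct loops of $f$ counted by $Y(o,r)$. Theorem 2 gives $\nu\lesssim r^{0.751}$. Since $r\ge\beta^{-0.9}$, the bound (13) is
$$\lessapprox\beta r^2\big(\beta^{-1}r^{-1.249}+r^{-0.248}\big)^{1/2}\lesssim\beta^{1.06}r^2 .$$
This is negligible.

**The case $j=0$.** Here $\beta R\le\beta^{0.099}$. Call a disc *crowded* if another disc lies within distance $\ell$ of it. Call $\Gamma$ *exceptional* if it meets a crowded disc or if $m(\Gamma)>\beta^{-1/100}$. Call the other components with $m(\Gamma)\ge1$ *ordinary*.

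By Lemma 2(b), the expected number of crowded discs is $\lessapprox\beta^2\ell^2r^2$. On $\Omega_1$, the sum of $m(\Gamma)$ over loops of nonzero weight is $\lessapprox\beta r^2$. So the exceptional class has $\nu\lessapprox\beta^{1.01}r^2$. With $\tau=1+\beta R\le2$, the bound (13) is $\lessapprox\beta^{1.005}r^2$, which is negligible.

For the ordinary class, $\Phi_{i,m}=0$ unless $m\le\beta^{-1/100}$ and $B_i$ is uncrowded. We modify the exploration so that it abandons a component on reaching a crowded disc, without revealing that disc. It then reveals $\lessapprox\beta^{-1/100}$ discs, at mutual distances at least $\ell$.

By Lemma 1(c), any two of them satisfy $\|P_iP_{i'}\|\lessapprox\beta^{1/20}$. The block Gram matrix of the revealed subspaces is therefore at least $\frac12I$. Hence $P\le2\sum P_{i'}$, where the sum is over the revealed discs.

Each disc is at distance at least $\ell/2$ from $X$. By Lemma 1(c) and (2),
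$$\sum_{x\in X\cap B(o,R)}\|P_{i'}K_x\|^2\lessapprox\sum_{\substack{t\text{ dyadic}\\ \ell/4\le t\le4R}}\frac{1+\beta t^2}t\lessapprox\ell^{-1}+\beta R .$$
So (12) holds with $\tau=\beta^{0.099}$. Since $\nu\lessapprox\beta r^2$, the bound (13) is again negligible.

By (11), we have proved that $\mathbb E[F(f)G_R]$ is negligible for $j\ge1$. For $j=0$ it equals $-\mathbb E[\mathbf 1_{\Omega_1}\Sigma\,G_R]$ up to a negligible error.

### 6.5. The main term

Let $j=0$. Put $t_x=-\sigma_xf_0(x)/\beta\in[-a,a]$ and
$$\Sigma'=\sum_{x\in X}w(\{x\})\,\mathbf 1\{\xi_x>t_x\}.$$
By (10), on $\Omega_1$ the indicators in $\Sigma$ and $\Sigma'$ can differ only if $|\xi_x-t_x|\lesssim\beta\Lambda^2$. The triangle inequality gives $\|\mathbf 1_{\Omega_1}(\Sigma-\Sigma')\|_2\lessapprox\beta r^2\sqrt\beta$. So replacing $\Sigma$ by $\Sigma'$ costs $\lessapprox\beta r^2\cdot\beta R$, which is negligible.

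Let $\phi$ be the standard normal density. For $x\in X\cap B(o,R)$,
$$\mathbb E[\mathbf 1\{\xi_x>t_x\}G_R\mid f_0]=H_{q-1}(t_x)\phi(t_x)\sum_{y\in X\cap B(o,R)}\langle v_x,v_y\rangle^q\ge c,$$
because the sum is $1+o(1)$. Moreover,
$$\mathbb E\sum_{x\in X}w(\{x\})=\lambda\int_Sw(\{x\})\,dx=\lambda r^2 .$$
By (7), $\mathbb E[\Sigma'G_R]\ge c\beta r^2$. Hence $\mathbb E[F(f)G_R]\le-c'\beta r^2$ for $j=0$. This proves (8) and the lower bound in Theorem 1. ∎

## 7. The upper bound

Let $f$ be standard Gaussian again, and use (1) with $r_0=2$. Let $\Pi$ be the projection onto the Wiener chaoses of order at least $4$. Then
$$N^{(j)}-\mathbb EN^{(j)}=\Pi N^{(j)}.$$
Indeed, $N^{(j)}$ is even, so its odd components vanish. It is rotation invariant and $\mathcal H$ is irreducible, so its second component is a multiple of $\|f\|^2-\dim\mathcal H$. That multiple is zero, because $N^{(j)}$ depends only on $f/\|f\|$.

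Fix $j$, and let $r=r_j$ and $s=50r+\log^2n$. Put $F'_o=\mathbb E[F_{j,o}(f)\mid P_{o,s}f]$. By Lemma 4, replacing $F_{j,o}$ by $F'_o$ changes $N^{(j)}$ by $O(1)$ in $L^2$. We claim that, with $D=D(o,o')$,
$$|\mathbb E[\Pi F'_o\cdot\Pi F'_{o'}]|\lesssim\frac sD\,\min\Big\{1,\frac{s^2}D\Big\}\,\|F\|_2^2. \tag{14}$$

Write $P=P_{o,s}$ and $P'=P_{o',s}$. Let $T,T'$ be the kernels of $F'_o,F'_{o'}$ in the chaos of order $k\ge4$. They lie in the ranges of $P^{\otimes k}$ and $P'^{\otimes k}$. Put $A=(PP'P)^{1/2}$ and $A'=(P'PP')^{1/2}$. The polar decomposition of $P'P$ gives
$$|\langle T,T'\rangle|^2\le\langle T,A^{\otimes k}T\rangle\,\langle T',A'^{\otimes k}T'\rangle .$$
Since $A\otimes A\le\frac12(A^2\otimes I+I\otimes A^2)$, $\|A\|\le1$ and $T$ is symmetric,
$$\langle T,A^{\otimes k}T\rangle\le\|A\|^2\,\big\langle T,(A^2\otimes I^{\otimes(k-1)})T\big\rangle .$$

The kernel $T$ is invariant under rotations about $o$. So in the last inner product we may replace $A^2$ by its average over these rotations. That average is diagonal in the basis $e_m^o$. By Lemma 1(c), its nonzero entries are $\|P'e^o_m\|^2\lesssim s/D$. The same lemma gives $\|A\|^2\lesssim\min\{1,s^2/D\}$. The argument for $T'$ is identical. Summing over $k$ proves (14).

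The integral of $(s/D)\min\{1,s^2/D\}$ over $o'\in S$ is $\lesssim s\min\{n,s^2\log n\}$. Therefore
$$\operatorname{Var}N^{(j)}\lesssim1+n^2(\log n)^C\,\|F\|_2^2\,\min\{nr^{-3},r^{-1}\}. \tag{15}$$
By Theorem 2, $\|F\|_2^2\lesssim_\varepsilon r^{3/2+\varepsilon}$. Also $\min\{nr^{-3/2},r^{1/2}\}\le n^{1/4}$. Summing standard deviations over the $O(\log n)$ scales gives $\operatorname{Var}N_n\le C_\varepsilon n^{9/4+\varepsilon}$. This completes the proof of Theorem 1. ∎

**Remark.** By (15), the estimate $\mathbb EY(o,r)^2\le C_\varepsilon r^{1+\varepsilon}$ would give $\operatorname{Var}N_n=n^{2+o(1)}$. The percolation model suggests the much stronger bound $\mathbb EY(o,r)^2=O(1)$. We have not proved either estimate.
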